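\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\bP}{{\mathbf P}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\wK}{\widetilde K}
\newcommand{\oK}{\overline K}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Zariski's problem for non-ruled varieties]
{Zariski's birational cancellation problem\\ for non-ruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

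\begin{abstract}
We prove that Zariski's birational cancellation problem has a negative answer for non-ruled varieties. In every sufficiently large dimension there are rationally connected complex varieties $X$ and $Y$, neither of them ruled, such that $X\times\bP^1$ and $Y\times\bP^1$ are birational but $X$ and $Y$ are not. We also give geometrically rational examples over every number field, and examples in every odd characteristic. The varieties come from two torsors under a torus that become isomorphic over the function field of a conic split by both of them. As an application, we find a rationally connected variety whose group of birational self-maps has two nonconjugate maximal tori of dimension one.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ denotes an algebraically closed field and $K$ an arbitrary field. Varieties are geometrically integral, and $X\approx Y$ means that $X$ and $Y$ are birational over their ground field.

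Recall that a variety $X$ is {\it ruled} if $X\approx Z\times\bP^1$ for some variety $Z$ over the same field. In its original form of 1949 (see \cite{Se}, \cite{Na}, \cite{Oh}), Zariski's cancellation problem concerns function fields and one variable: it asks whether
\begin{equation}\label{canc}
X\times\bP^1\approx Y\times\bP^1\quad\Longrightarrow\quad X\approx Y.
\end{equation}
In characteristic zero this holds if $X$ is not uniruled \cite{Na}, \cite{Oh}. It also holds for curves over any field \cite{De}. This includes the conics without rational points, which are uniruled but not ruled.

In general \eqref{canc} is false. Indeed, there are stably rational nonrational varieties $Z$ \cite{BCSS}, and if $l$ is the largest integer for which $X:=Z\times\bP^l$ is not rational, then \eqref{canc} fails for $X$ and a projective space $Y$. Here $Y$ is ruled, and so is $X$ unless $l=0$. For the threefolds of \cite{BCSS} one has $l\leqslant 1$ by \cite{SB}. For the stably rational cubic threefolds recently found in \cite{TZ} one has $l\geqslant1$ by \cite{GX}. We know of no counterexample to \eqref{canc} in which either variety has been shown to be non-ruled. Thus the following case lies between the positive results and the counterexamples.

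\vskip 2mm

\noindent{\bf Zariski's Problem for Non-ruled Varieties.} Does \eqref{canc} hold if $X$ is not ruled? Does it hold at least if neither $X$ nor $Y$ is ruled?

\vskip 2mm

The problem is related to Amitsur's conjecture on Severi--Brauer varieties \cite{Am}, which is now known when the index is not a prime power \cite{Ko25}. Let $A$ and $B$ be division algebras of degree and exponent $8$ with $[B]=5[A]$. Their Severi--Brauer varieties are incompressible \cite{Ka}, hence not ruled. They become birational after multiplication by $\bP^1$, because $4[A]$ is the class of a conic (cf.\ the proof of Theorem \ref{struct}). So a positive answer would imply Amitsur's conjecture for this pair.

We answer both questions in the negative.

\begin{theorem}[{{\rm Failure of cancellation}}]\label{main}
Let ${\rm char}\,k=0$. In every sufficiently large dimension there are smooth projective rationally connected $k$-varieties $X$ and $Y$ such that
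\begin{enumerate}[\hskip 4.2mm\rm(i)]
\item neither $X$ nor $Y$ is ruled;
\item $X\not\approx Y$;
\item $X\times\bP^1\approx Y\times\bP^1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{{\rm Nonclosed fields}}]\label{noncl}
Let $K$ be a number field, or let $K=k(x,y)$ with ${\rm char}\,k\neq2$. Then there are geometrically rational $K$-varieties $X$ and $Y$ with properties {\rm(i)--(iii)} of Theorem {\rm\ref{main}}.
\end{theorem}

Theorem \ref{main} shows that ``not uniruled'' cannot be weakened to ``not ruled'' in the result quoted from \cite{Na}. Theorem \ref{noncl} shows that the result of \cite{De} on conics does not extend to non-ruled geometrically rational varieties of higher dimension. The same construction has two further consequences.

\begin{corollary}[{{\rm Odd characteristic}}]\label{odd}
If ${\rm char}\,k>2$, then there are $k$-varieties $X$ and $Y$ with properties {\rm(i)--(iii)} of Theorem {\rm\ref{main}}.
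\end{corollary}

\begin{corollary}[{{\rm Maximal tori}}]\label{tori}
Let ${\rm char}\,k=0$. In every sufficiently large dimension there is a rationally connected $k$-variety $W$ such that $\Bir W$ contains two nonconjugate maximal tori of dimension one.
\end{corollary}

The dimensions of our examples are very large, and we do not try to minimize them. The examples do not decide whether $X\times\bP^1$ can be rational for a non-ruled $X$, nor do they decide the case of Amitsur's conjecture mentioned above.

In view of (iii), no stable birational invariant can prove (ii). Our tool for (i) and (ii) is a condition on the character lattice of a torus. For a $K$-torus $T$, let $M$ and $N$ be its lattices of characters and cocharacters, let $\wK$ be its minimal splitting field, and let $\Gamma:={\rm Gal}(\wK/K)\subset{\rm GL}(M)$.

\begin{definition}[{{\rm Wide tori}}]\label{wide}
A $K$-torus $T$ of dimension $\geqslant2$ is called {\it wide} if $-1\in\Gamma$ and, for all nonzero $\chi\in M$ and $v\in N$, there is $\gamma\in\Gamma$ with $\langle\gamma\chi,v\rangle\geqslant5$.
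\end{definition}

\begin{theorem}[{{\rm Torsors under wide tori}}]\label{rig}
Let $X$ and $X'$ be torsors under wide $K$-tori $T$ and $T'$.
\begin{enumerate}[\hskip 4.2mm\rm(i)]
\item $X$ is not ruled.
\item Every birational $K$-map $X\dashrightarrow X'$ is an isomorphism, equivariant with respect to a $K$-isomorphism $T\to T'$.
\end{enumerate}
\end{theorem}

The next theorem lets us pass from the generic fiber of a fibration to its total space, even when the base is rational.

\begin{theorem}[{{\rm Recovering the base}}]\label{rel}
Let ${\rm char}\,k=0$, let $K$ be a finitely generated extension of $k$, and let $X$ be a torsor under a wide $K$-torus $T$. Assume that $\wK$ is of general type over $k$ and that $\rk(\gamma-1)\geqslant4$ for every $\gamma\neq1$ in $\Gamma$.
\begin{enumerate}[\hskip 4.2mm\rm(i)]
\item A $k$-variety with function field $K(X)$ is not ruled.
\item If $(K',T',X')$ is another such triple, then every $k$-isomorphism $K(X)\to K'(X')$ maps $K$ onto $K'$.
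\end{enumerate}
\end{theorem}

Several ingredients of the proofs have known sources. The use of the threshold at which adjunction terminates is the Noether--Fano method, as in \cite{IM}. We bound singularities by means of Frobenius, in the spirit of \cite{HW}. Passing through the product with a Severi--Brauer variety goes back to \cite{Am} and is used for conics in \cite{Ko05}. Nonprincipal cyclotomic ideals entered rationality problems in \cite{Sw}, and our choice of an ideal by counting is akin to the averaging over lattices with cyclotomic symmetry in \cite{Ve}.

Section \ref{proofs} contains the proofs of Theorems \ref{rig} and \ref{rel}. In Section \ref{constr} we construct the pairs of torsors, establish their properties (Theorem \ref{struct}), and deduce Theorems \ref{main}, \ref{noncl} and Corollaries \ref{odd}, \ref{tori}.

\vskip 2mm

\noindent{\it Notation and conventions.} A {\it valuation} of a function field always means a divisorial one, i.e., the order of vanishing along a prime divisor on a normal model; its value group is $\bZ$. A {\it form of weight} $m\geqslant1$ is a nonzero rational section of the $m$th power of the canonical sheaf. For such a form $\theta$ and a valuation $w$ we put
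\[
A_w(\theta):=1+\ord_w(\theta)/m.
\]
This number does not change when $\theta$ is replaced by a power. We write $\oK$ for an algebraic closure of $K$, and $\Br(L/F)$ for the kernel of $\Br F\to\Br L$.

\section{Proofs of Theorems \ref{rig} and \ref{rel}}\label{proofs}

For a lattice $M$ with basis $\chi_1,\ldots,\chi_n$ and a field $E$, we denote by $e^\chi$, $\chi\in M$, the monomials in the group algebra $E[M]$, and by $E(M)$ its field of fractions. We put
\[
\omega:=\dlog e^{\chi_1}\wedge\cdots\wedge\dlog e^{\chi_n}.
\]

\begin{lemma}\label{frob}
Let $E$ be a finitely generated extension of $k$ with a separating transcendence basis $y_1,\ldots,y_d$, $d\geqslant 0$, and let
\[
\Omega:=\dlog y_1\wedge\cdots\wedge\dlog y_d\wedge\omega.
\]
Let $f=\sum f_\chi$, where $f_\chi\in Ee^\chi$, be a nonzero element of $E[M]$ with Newton polytope $\Pi$. Let $c>0$ be a real number such that $(\Pi-\Pi)\cap cM=\{0\}$. Then, for every vertex $\chi$ of $\,\Pi$ and every valuation $w$ of $E(M)/k$,
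\[
w(f)\leqslant w(f_\chi)+cA_w(\Omega).
\]
In particular, taking $f=1$, we have $A_w(\Omega)\geqslant0$.
\end{lemma}

\begin{proof}
Dividing by $f_\chi$, we may assume that $\chi=0$ and $f_0=1$.

1. Let ${\rm char}\,k=p>0$, and let $\mathcal C$ be the Cartier operator on differential forms of top degree. We recall its description. If $t_1,\ldots,t_s$ is a $p$-basis of the field and $g=\sum g_I^p\,t^I$, where $I\in\{0,\ldots,p-1\}^s$, then
\begin{equation}\label{cart}
\mathcal C(g\,\dlog t_1\wedge\cdots\wedge\dlog t_s)=g_0\,\dlog t_1\wedge\cdots\wedge\dlog t_s.
\end{equation}
Take for $t_1$ a uniformizer of $w$, and for $t_2,\ldots,t_s$ units whose residues form a $p$-basis of the residue field. Then $w(g)\leqslant pw(g_0)$, so
\begin{equation}\label{cartA}
A_w(\mathcal C\theta)\geqslant A_w(\theta)/p\quad\mbox{whenever $\mathcal C\theta\neq0$.}
\end{equation}

Let $q=p^i$ be large and let $j:=\lfloor q/c\rfloor$. Since $0$ is a vertex of $\Pi$, the constant term of $f^j$ is $1$. All exponents of $f^j$ lie in $j\Pi\subset(q/c)(\Pi-\Pi)$, and this set meets $qM$ only at $0$. Applying \eqref{cart} to the $p$-basis $y_1,\ldots,y_d,e^{\chi_1},\ldots,e^{\chi_n}$, we obtain $\mathcal C^i(f^j\Omega)=\Omega$. By \eqref{cartA},
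\[
qA_w(\Omega)\geqslant jw(f)+A_w(\Omega).
\]
It remains to divide by $j$ and let $q\to\infty$.

2. Let ${\rm char}\,k=0$. Choose a smooth affine model $B$ of $E$ on which the $y_i$ are invertible \'etale coordinates and the nonzero coefficients of $f$ are invertible. Choose a smooth affine model $U$ of $E(M)$ on which $w$ is the order along a smooth irreducible divisor $D={\rm div}(\pi)$. After shrinking $U$, the set $U\setminus D$ is identified with an open subset of $B\times\Gm^n$, the function $f$ is a power of $\pi$ times a unit, and $\Omega$ is a power of $\pi$ times a generator of the canonical sheaf of $U$.

These data are defined over a finitely generated subring of $k$. All the listed properties persist in the geometric fiber over a general closed point of its spectrum. In that fiber $\Pi$, $w(f)$ and $A_w(\Omega)$ are unchanged, so step 1 applies.
\end{proof}

Consider a function field over an algebraically closed field, and a finite set $V$ of its nonzero elements with $1\in V$. Put $w(V):=\min_{f\in V}w(f)$. For a rational number $\mu\geqslant0$, we call a form $\theta$ {\it $\mu$-adjoint to $V$} if
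\begin{equation}\label{adj}
A_w(\theta)-\mu\, w(V)\geqslant1
\end{equation}
for every valuation $w$. This notion involves no choice of a model.

\begin{lemma}\label{ruled}
If the function field is $E(u)$, with $u$ transcendental over $E$, and $V\subset E$, then no form is $\mu$-adjoint to $V$ for any $\mu$.
\end{lemma}

\begin{proof}
Write $\theta=g\cdot(\eta\wedge du)^m$, where $\eta$ is a form of weight one of $E$. The closed points of $\bP^1_E$ give valuations with $w(V)=0$. For them \eqref{adj} says that $g\,(du)^m$ is a regular pluricanonical form on $\bP^1_E$, which is impossible.
\end{proof}

Now let $X$ be a torsor under a wide $K$-torus $T$ of dimension $n$. By Hilbert's Theorem 90, $X$ has a $\wK$-point. Fixing one, we obtain
\[
\wK[X]=\wK[M],\qquad \gamma(e^\chi)\in\wK^\times e^{\gamma\chi}\quad\mbox{for $\gamma\in\Gamma$}.
\]
As a form over $\wK$, the form $\omega$ is $\Gamma$-invariant up to sign.

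Let $V\subset K(X)^\times$ be a finite set such that $1\in V$ and $V\not\subset K$. Choose $g\in\wK(X)^\times$ such that the elements of $gV$ lie in $\wK[M]$ and have no common factor. Let $\Delta$ be the convex hull of all their exponents; it is not a point.

The element $g$ is unique up to a unit of $\wK[M]$, and $\Gamma$ fixes $V$. Hence, for every $\gamma\in\Gamma$, there is $\chi_\gamma\in M$ such that
\begin{equation}\label{gg}
\gamma(g)\in\wK^\times e^{\chi_\gamma}g,\qquad\gamma\Delta=\Delta+\chi_\gamma.
\end{equation}
The case $\gamma=-1$ shows that $\Delta$ has a center of symmetry $z\in\frac12M$. Then $\gamma z=z+\chi_\gamma$ for all $\gamma$, and $\Delta_0:=\Delta-z$ is $\Gamma$-stable. For $v\in N$ put
\[
h(v):=\max_{\chi\in\Delta_0}\langle\chi,v\rangle\in\tfrac12\bZ.
\]
Since $T$ is wide, $h(v)>0$ for $v\neq0$. Let $\lambda:=\min_{v\neq0}h(v)$, and call $v$ {\it minimal} if $h(v)=\lambda$. The minimal vectors are primitive and form a $\Gamma$-stable set. By wideness they span $N\otimes\bQ$.

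If $\chi\in M$ and $\frac{4\lambda}{9}\chi\in\Delta-\Delta=2\Delta_0$, then $\langle\gamma\chi,v\rangle\leqslant\frac92$ for all $\gamma\in\Gamma$ and all minimal $v$. Therefore
\begin{equation}\label{small}
(\Delta-\Delta)\cap\tfrac{4\lambda}{9}M=\{0\}.
\end{equation}

For a primitive $v\in N$, let $w_v$ be the monomial valuation of $\oK(X)/\oK$; its value at a Laurent polynomial is the minimum of $\langle\chi,v\rangle$ over the exponents $\chi$. We have $A_{w_v}(\omega)=0$. For sufficiently divisible $m$ and a valuation $w$ of $\oK(X)/\oK$, put
\[
\theta_0:=(e^z/g)^{m/\lambda}\,\omega^m,\qquad \delta(w):=A_w(\theta_0)-w(V)/\lambda-1.
\]

\begin{lemma}\label{thr}
The following holds in $\oK(X)/\oK$.
\begin{enumerate}[\hskip 4.2mm\rm(a)]
\item The form $\theta_0$ is $1/\lambda$-adjoint to $V$. The set $\mathcal Z:=\{w\mid\delta(w)=0\}$ consists of the prime divisors of $X_{\oK}$ and the valuations $w_v$ with $v$ minimal.
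\item No form is $\mu$-adjoint to $V$ for $\mu<1/\lambda$. Every $1/\lambda$-adjoint form has a power that is a constant multiple of a power of $\theta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given $w$, define $v\in N$ by $\langle\chi,v\rangle=w(e^\chi)$. Then
\begin{equation}\label{delta}
\delta(w)=A_w(\omega)-1-\big(w(gV)-\langle z,v\rangle\big)/\lambda.
\end{equation}
Choose a vertex $\chi$ of $\Delta$ with $\langle\chi-z,v\rangle=-h(v)$, and an element $f\in gV$ in which $e^\chi$ occurs. By \eqref{small}, Lemma \ref{frob} applies to $f$ with $E=k=\oK$ and $c=4\lambda/9$. It gives
\begin{equation}\label{est}
\delta(w)\geqslant\tfrac59A_w(\omega)+h(v)/\lambda-1.
\end{equation}

Let $v\neq0$. Then $\delta(w)\geqslant0$, and equality forces $v$ to be minimal and $A_w(\omega)$ to vanish. If $A_w(\omega)=0$, then Lemma \ref{frob}, applied to an arbitrary Laurent polynomial with $c$ large, shows that $w=w_v$. Conversely, $\delta(w_v)=0$ for minimal $v$ by \eqref{delta}.

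Let $v=0$. Then $w$ has a center on the smooth variety $X_{\oK}$, whose canonical sheaf is generated by $\omega$. If the center is a divisor, then $A_w(\omega)=1$ and $w(gV)=0$, so $\delta(w)=0$. Otherwise $A_w(\omega)\geqslant2$, and \eqref{est} gives $\delta(w)\geqslant\frac19$.

(b) Let $\theta$ be $\mu$-adjoint. After passing to a power, write $\theta=f\cdot(e^z/g)^{m\mu}\omega^m$. Condition \eqref{adj} at the prime divisors of $X_{\oK}$ says that $f\in\oK[M]$. At $w_v$, with $v$ minimal, it says that
\[
w_v(f)\geqslant m(1-\mu\lambda).
\]
Since $-v$ is also minimal and $w_v(f)+w_{-v}(f)\leqslant0$, we get $\mu\geqslant1/\lambda$. If $\mu=1/\lambda$, then the exponents of $f$ are orthogonal to all minimal vectors, so $f$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{rig}}]\

(i) Suppose that $K(X)=E(u)$, where $K\subset E$ and $u$ is transcendental over $E$. Since $n\geqslant2$, there is $f\in E\setminus K$. For $V=\{1,f\}$, Lemma \ref{thr}(a) contradicts Lemma \ref{ruled} applied to $\oK(X)=(\oK E)(u)$.

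(ii) Identify $K(X)$ with $K(X')$ by the given map, and use the same set $V$ for both torsors. By Lemma \ref{thr}, the number $\lambda$, the function $\delta$ and the set $\mathcal Z$ depend only on $V$ and the field $\oK(X)$. So they are the same for $X$ and $X'$. We claim that $w\in\mathcal Z$ is a prime divisor of $X_{\oK}$ if and only if
\begin{equation}\label{pole}
\begin{gathered}
\mbox{there is $\varphi\in\oK(X)^\times$ such that $w(\varphi)=-1$}\\
\mbox{and $w'(\varphi)\geqslant0$ for all $w'\in\mathcal Z\setminus\{w\}$.}
\end{gathered}
\end{equation}

If $w$ is the divisor of an irreducible $f\in\oK[M]$, take $\varphi=e^\chi/f$, where $\chi$ is any exponent of $f$. Suppose that \eqref{pole} holds for $w=w_v$. Then $\varphi\in\oK[M]$, and some exponent $\chi$ of $\varphi$ satisfies $\langle\chi,v\rangle=-1$ and $\langle\chi,\gamma v\rangle\geqslant-1$ for all $\gamma\in\Gamma$. As $-1\in\Gamma$, we get $|\langle\gamma\chi,v\rangle|\leqslant1$ for all $\gamma$, contrary to wideness. The claim follows.

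Thus $X_{\oK}$ and $X'_{\oK}$ have the same prime divisors. They are normal and affine, so $\oK[X]=\oK[X']$, and the given map is an isomorphism. The units of $\oK[M]$ are the scalar multiples of monomials. Hence this isomorphism induces a Galois-equivariant isomorphism of the character lattices and respects the gradings by them. This is the required equivariance.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{rel}}]\

1. Let $V$, $g$, $\Delta$, $z$, $\lambda$ be as above. Fix a vertex $\chi$ of $\Delta$ and an element $f\in gV$ whose term $f_\chi\in\wK e^\chi$ is nonzero. Put
\[
G:=\prod_{\gamma\in\Gamma}\gamma(f_\chi/g)\in K(X).
\]
By \eqref{gg}, $\gamma(f_\chi/g)\in\wK^\times e^{\gamma(\chi-z)+z}/g$. Since $-1\in\Gamma$, it follows that
\begin{equation}\label{G}
G\in\wK^\times(e^z/g)^{|\Gamma|}.
\end{equation}
Let $m$ be sufficiently divisible, and let $\eta$ be a $\Gamma$-invariant form of weight $m$ of $\wK/k$ that is regular on a smooth projective model. Such forms exist, and $K$ is algebraic over the field generated by their ratios, because $\wK$ is of general type and its canonical ring is integral over the ring of invariants. Then
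\[
\theta:=G^{m/(\lambda|\Gamma|)}\,\eta\otimes\omega^m
\]
is a form of $K(X)/k$. We shall show that it is $1/\lambda$-adjoint to $V$.

The valuations of $K(X)/k$ that are trivial on $K$ are precisely the restrictions of the valuations of $\oK(X)/\oK$, and the latter are unramified over them. For these valuations \eqref{adj} follows from \eqref{G} and Lemma \ref{thr}(a).

Let $w'$ be a valuation of $K(X)/k$ that is nontrivial on $K$. Let $w$ be a valuation of $\wK(X)$ above it, with ramification index $\rho$. Then $A_w(\theta)=\rho A_{w'}(\theta)$ and $w(V)=\rho\,w'(V)$, so we have to prove that
\begin{equation}\label{need}
A_w(\theta)-w(V)/\lambda\geqslant\rho.
\end{equation}

2. The restriction of $w$ to $\wK$ is a positive integral multiple of a valuation $w_0$ of $\wK/k$. Choose a uniformizer $y_1$ of $w_0$ and units $y_2,\ldots,y_d$ whose residues form a transcendence basis of its residue field. Put
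\[
\eta_0:=\dlog y_1\wedge\cdots\wedge\dlog y_d,\qquad\Omega:=\eta_0\wedge\omega.
\]
Since $\eta_0$ has a simple pole along $w_0$ and $\eta$ is regular, $w(\eta/\eta_0^m)\geqslant m$. Hence
\[
A_w(\theta)\geqslant1+A_w(\Omega)+\frac{w(G)}{\lambda|\Gamma|}.
\]
For every $\gamma\in\Gamma$ we have $\gamma(f)/\gamma(g)=f/g\in V$, and the Newton polytope of $\gamma(f)$ lies in a translate of $\Delta$. So \eqref{small} and Lemma \ref{frob} with $E=\wK$ give
\[
w(V)\leqslant w\big(\gamma(f_\chi/g)\big)+\tfrac{4\lambda}{9}A_w(\Omega).
\]
Averaging over $\Gamma$ and combining the two inequalities, we obtain
\begin{equation}\label{vert}
A_w(\theta)-w(V)/\lambda\geqslant1+\tfrac59A_w(\Omega).
\end{equation}
This proves \eqref{need} if $\rho=1$.

3. Let $\rho>1$. By \eqref{vert}, it suffices to show that $A_w(\Omega)\geqslant2\rho$. The inertia group of $w$ is generated by an element $\gamma\in\Gamma$ of order $\rho$. Let $\mathcal O$ be the ring of $w$. Choose a uniformizer $\pi$ with $\gamma(\pi)=\varepsilon\pi$, where $\varepsilon\in k$ is a primitive $\rho$th root of unity. Choose also $\gamma$-invariant units $t_2,\ldots,t_{n+d}$ whose residues form a transcendence basis of the residue field.

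The $\mathcal O$-module $\mathcal D$ of logarithmic differentials over $k$ has the $\gamma$-invariant basis $\dlog\pi,dt_2,\ldots,dt_{n+d}$. Hence an element of $\mathcal D$ on which $\gamma$ acts by $\varepsilon^j$, where $0\leqslant j<\rho$, lies in $\pi^j\mathcal D$. The number $A_w(\Omega)$ is the order of vanishing of $\Omega$ as an element of $\bigwedge^{n+d}\mathcal D$.

Let $\mathcal D_0\subset\mathcal D$ be the submodule spanned by $\dlog c$, $c\in\wK^\times$. It is $\gamma$-stable and is already spanned by the $\dlog y_i$, so $\eta_0\wedge\mathcal D_0=0$. The linear map
\[
M\otimes k\to\mathcal D/\mathcal D_0,\qquad\chi\mapsto\dlog e^\chi,
\]
commutes with $\gamma$. Choose an eigenbasis of $M\otimes k$, with eigenvalues $\varepsilon^{j_1},\ldots,\varepsilon^{j_n}$, $0\leqslant j_i<\rho$. Lift its image to elements $\omega_1,\ldots,\omega_n$ of the corresponding eigenspaces of $\mathcal D$. Then $\Omega$ is a constant multiple of $\eta_0\wedge\omega_1\wedge\cdots\wedge\omega_n$. The eigenvalues of $\gamma$ on the lattice $M$ are permuted by inversion, so
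\[
A_w(\Omega)\geqslant j_1+\cdots+j_n=\tfrac12\,\rho\rk(\gamma-1)\geqslant2\rho.
\]
Thus $\theta$ is $1/\lambda$-adjoint to $V$.

4. Suppose that $K(X)=E(u)$, where $k\subset E$ and $u$ is transcendental over $E$. Since $n\geqslant2$, comparison of transcendence degrees gives an element $f\in E\setminus K$. For $V=\{1,f\}$, the existence of $\theta$ contradicts Lemma \ref{ruled}. This proves (i).

Return to an arbitrary $V$. A $\mu$-adjoint form of $K(X)/k$, divided by a form of $K/k$ of the same weight, is a $\mu$-adjoint form of $\oK(X)/\oK$. By Lemma \ref{thr}(b), $1/\lambda$ is therefore the least $\mu$ for which $K(X)/k$ has a $\mu$-adjoint form, and the ratio of two $1/\lambda$-adjoint forms of equal weight lies in $K$. By steps 1--3, these ratios include the ratios of the forms $\eta$. So $K$ is the algebraic closure in $K(X)$ of the field that they generate over $k$.

This description of $K$ uses only $V$ and the extension $K(X)/k$. Taking $V$ to generate this extension, we obtain (ii).
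\end{proof}

\section{Construction of the pairs of torsors}\label{constr}

Let $r\geqslant4$ be a power of $2$, let $n:=2r$, and let $\zeta$ be a primitive complex root of unity of order $2n$. Put
\[
R:=\bZ[\zeta^2],\qquad\Lambda:=\bZ[\zeta]=R\oplus\zeta R.
\]
These rings have ranks $r$ and $n$. Let $\tau$ be the multiplication by $\zeta$ on $\Lambda$, and let $\sigma$ be the ring automorphism with $\sigma(\zeta)=-\zeta$. They generate a group $\Gamma$ of order $4n$, with defining relations
\begin{equation}\label{relat}
\tau^{2n}=\sigma^2=1,\qquad\sigma\tau\sigma=\tau^{n+1}.
\end{equation}
Here $\tau^n=-1$, and $\tau^2$ is central. The elements of $\Gamma$ are $R$-linear, so
\begin{equation}\label{rank}
\rk(\gamma-1)\geqslant r\geqslant4\quad\mbox{for every $\gamma\neq1$.}
\end{equation}
Every nonzero ideal $I$ of $R$ gives a $\Gamma$-stable lattice $N_I:=I\oplus\zeta I$.

\begin{lemma}\label{ideal}
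If $r$ is sufficiently large, there is an ideal $I\subset R$ of odd index with the following property: for all nonzero $\chi\in{\rm Hom}(N_I,\bZ)$ and $v\in N_I$, there is $\gamma\in\Gamma$ with $\chi(\gamma v)\geqslant5$.
\end{lemma}

\begin{proof}
Suppose that the property fails for $I$, $\chi$, $v$. Then $|\chi(\gamma v)|\leqslant4$ for all $\gamma$. Write $v=v_1+\zeta v_2$ with $v_i\in I$. Replacing $v$ by $\tau^{-1}v$ if necessary, we may assume that $v_1\neq0$. Since $2v_1=v+\sigma v$,
\begin{equation}\label{four}
|\chi(\zeta^jv_1)|\leqslant4\quad\mbox{for all $j$.}
\end{equation}
Choose $i\in\{0,1\}$ such that $\chi$ is nonzero on $\zeta^iI$. The inverse different of $R$ is $r^{-1}R$, so there is a nonzero $b\in I^{-1}$ such that $\chi(\zeta^ia)=\Tr(ab)/r$ for all $a\in I$.

Put $c:=bv_1\in R$. Its coordinates in the basis $\zeta^{2j}$, $0\leqslant j<r$, are the numbers $\Tr(c\,\zeta^{-2j})/r$. By \eqref{four} they lie in $[-4,4]$. So there are at most $9^r$ possibilities for $c$. Moreover, the integral ideal $bI$ lies in the class of $I$ and divides $cR$.

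The norm of $c$ is at most $(4r)^r\leqslant(2r)^{2r}$. Every nonzero prime ideal of $R$ of odd norm has norm congruent to $1$ modulo $2r$, and the prime ideal above $2$ is principal. So $cR$ has at most $2r$ nonprincipal prime factors, counted with multiplicity, and its divisors fall into at most $4^r$ classes.

Thus the property can fail only for ideals from at most $36^r$ classes. On the other hand, the logarithm of the relative class number of $\bQ(\zeta^2)$ is asymptotic to $\frac14r\log(2r)$ as $r\to\infty$ \cite[Thm.\,4.20]{Wa}. So, for large $r$, some class remains. Like every class, it contains an ideal of odd index.
\end{proof}

From now on $r$ and $I$ are fixed as in Lemma \ref{ideal}.

\vskip 2mm

\noindent{\it Construction}

\vskip 1mm

Let $\wK/K$ be a Galois extension with group $\Gamma$. Put
\[
L:=\wK^{\langle\sigma\rangle},\qquad F:=\wK^{\langle\sigma,\tau^n\rangle}.
\]
Then $L/F$ is quadratic, and $F/K$ is cyclic of degree $n$, with Galois group generated by $\tau$. Let $T$ and $T_0$ be the $K$-tori with cocharacter lattices $N_I$ and $\Lambda$. By Lemma \ref{ideal}, $T$ is wide. The ring $R$ acts on both tori. The commutant of $\Gamma$ in ${\rm End}(\Lambda\otimes\bQ)$ is $\bQ(\zeta^2)$, so
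\begin{equation}\label{aut}
{\rm Aut}_K\,T=R^\times.
\end{equation}

The map $\gamma\mapsto\gamma(1)$ identifies $\Lambda$ with the quotient of $\bZ[\Gamma/\langle\sigma\rangle]$ by the image of $1+\tau^n$. In other words,
\[
T_0={\rm R}_{L/K}\Gm/{\rm R}_{F/K}\Gm.
\]
By Shapiro's lemma and Hilbert's Theorem 90, $H^1(K,T_0)=\Br(L/F)$. The action of $\zeta^2\in R$ on $T_0$ is induced by one of the automorphisms $\tau^{\pm2}$ of $L$; the sign plays no role below.

The inclusion $N_I\subset\Lambda$ gives an $R$-linear isogeny $T\to T_0$. It has an inverse up to multiplication by the odd number $[R:I]$, while the first cohomology groups of both tori are killed by $|\Gamma|$, a power of $2$. Hence we obtain an isomorphism
\begin{equation}\label{H1}
H^1(K,T)\simeq\Br(L/F),\quad\mbox{under which $\zeta^2$ acts as $\tau^{\pm2}$.}
\end{equation}
It is compatible with all extensions of $K$ that are linearly disjoint from $\wK$. For $\beta\in\Br(L/F)$, let $X_\beta$ denote the corresponding $T$-torsor.

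We call a class $\beta\in\Br F$ {\it admissible} if
\begin{enumerate}[\hskip 4.2mm\rm(a)]
\item $L$ splits both $\beta$ and $\tau\beta$;
\item $\alpha:=\Cor_{F/K}\beta$ is the class of a quaternion algebra over $K$;
\item the restriction $\alpha_F=\sum_{j=0}^{n-1}\tau^j\beta$ is nonzero.
\end{enumerate}
Since $\tau^2L=L$, condition (a) implies that all $\tau^j\beta$, and hence $\alpha_F$, lie in $\Br(L/F)$. To an admissible class we attach the pair
\begin{equation}\label{pair}
X:=X_\beta,\qquad Y:=X_{\beta+\alpha_F}.
\end{equation}

\begin{theorem}[{{\rm Properties of the pairs}}]\label{struct}
If $\beta$ is admissible, then the $K$-varieties \eqref{pair} have properties {\rm(i)--(iii)} of Theorem {\rm\ref{main}}.
\end{theorem}

\begin{proof}
Property (i) follows from Theorem \ref{rig}(i).

Suppose that $X\approx Y$. By Theorem \ref{rig}(ii), \eqref{aut} and \eqref{H1}, there is a polynomial $\phi$ with integer coefficients such that $\phi(\tau^2)\beta=\beta+\alpha_F$. Since $2\beta=0$, this means that $\beta$ is killed by the element
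\[
1+\phi(\tau^2)+\Sigma,\qquad\mbox{where}\quad\Sigma:=1+\tau+\cdots+\tau^{n-1},
\]
of the ring ${\mathbf F}_2[\tau]/(\tau^n-1)$. This element is nonzero, because the coefficient of $\tau$ in it is $1$. As $n$ is a power of $2$, we have $\tau^n-1=(\tau-1)^n$, so every nonzero ideal of this ring contains $(\tau-1)^{n-1}=\Sigma$. Hence $\alpha_F=\Sigma\beta=0$, contrary to (c). This proves (ii).

Let $C$ be the conic over $K$ with class $\alpha$. The torsor $X$ has a point over $K(X)$, so $\beta$ vanishes over $F(X)$. Therefore $\alpha=\Cor\beta$ vanishes over $K(X)$, and
\[
X\times C\approx X\times\bP^1.
\]
Since $\Cor(\beta+\alpha_F)=\alpha+n\alpha=\alpha$, the same argument gives
\[
Y\times C\approx Y\times\bP^1.
\]
Finally, $\alpha$ vanishes over $K(C)$, so $X$ and $Y$ become isomorphic over this field. Thus $X\times C\approx Y\times C$, and (iii) follows.
\end{proof}

\begin{example}[Number fields]\label{exnum}
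Let $K$ be a number field. By Shafarevich's theorem, every finite solvable group is a Galois group over $K$ \cite[Thm.\,9.6.1]{NSW}, so an extension $\wK/K$ with group $\Gamma$ exists. By Chebotarev's theorem there are two unramified primes $\mathfrak p_1$, $\mathfrak p_2$ of $K$ whose Frobenius is the central element $\tau^n$. They split completely in $F$, and all primes of $F$ above them are inert in $L$.

Choose one prime of $F$ above each $\mathfrak p_i$. Let $\beta\in\Br F$ have invariant $\frac12$ at these two primes and $0$ at all other places. Then (a) holds. The class $\alpha$ has invariant $\frac12$ at $\mathfrak p_1$, $\mathfrak p_2$ and $0$ elsewhere, which gives (b) and (c). So $\beta$ is admissible.
\end{example}

\begin{example}[Rational function fields in two variables]\label{exfun}
Let ${\rm char}\,k\neq2$ and $K=k(x,y)$. Put $\wK:=k(s,a,b,y)$, where
\begin{equation}\label{curve}
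s^n=x,\qquad a^2=s(1+s^r),\qquad b^2=s(1-s^r).
\end{equation}
None of $a^2$, $b^2$, $a^2b^2$ is a square in $k(s)$, so $[\wK:K]=4n$. Let $\xi\in k$ be a primitive root of unity of order $2n$. The formulas
\[
\tau(s,a,b)=(\xi^2s,\xi b,\xi a),\qquad\sigma(s,a,b)=(s,a,-b)
\]
define $K$-automorphisms of $\wK$ that satisfy \eqref{relat} and generate a group of order $4n$. So ${\rm Gal}(\wK/K)=\Gamma$, and
\[
F=k(s,y),\qquad L=F(a),\qquad\tau^{-1}L=F(b).
\]
Consider the quaternion class
\[
\beta:=(a^2,\Phi)\in\Br F,\qquad\Phi:=b^2-a^2(y+s)^2\in k(s)[y].
\]
It is split by $L$. It is also split by $F(b)$, because $\Phi$ is the norm of $b+a(y+s)$ from $F(a,b)$ to $F(b)$. So (a) holds.

The quadratic polynomials $\tau^j\Phi\in k(s)[y]$, $0\leqslant j<n$, are irreducible. They are pairwise nonproportional, because the sum of the roots of $\tau^j\Phi$ is $-2\xi^{2j}s$. So the residue of $\alpha_F=\sum\tau^j\beta$ at $\Phi=0$ is the square class of $a^2$ in the residue field $k(s,ab)$. This class is nontrivial, which gives (c).

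Finally, over the function field of a surface over $k$, the index of a Brauer class of order prime to ${\rm char}\,k$ equals its order \cite{dJ}. This gives (b), so $\beta$ is admissible.

Let $K'$ be a finite extension of odd degree of a purely transcendental extension of $K$. Then $K'$ is linearly disjoint from $\wK$, and $\Br F\to\Br FK'$ is injective on the elements of order $2$. Hence $\beta$ remains admissible for $\wK K'/K'$.
\end{example}

\begin{proof}[Proof of Theorem {\rm\ref{noncl}}]
Torsors under tori are geometrically rational. So it suffices to apply Theorem \ref{struct} to Examples \ref{exnum} and \ref{exfun}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]\

1. We construct examples of dimension $n+d$ for every $d\geqslant2$. Fix an odd integer $\ell\geqslant d+2$ and general homogeneous polynomials $P,Q\in k[u_0,\ldots,u_d]$ of degree $\ell$. The hypersurfaces
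\[
H_0:=\{P=0\},\qquad H_1:=\{P=Q\},\qquad H_\infty:=\{Q=0\}
\]
in $\bP^d$ are smooth, and so is their intersection. They are pairwise projectively inequivalent and have no nontrivial projective automorphisms (see \cite{Pn05}).

Let $K:=k(\bP^d)$, and put $x:=P/Q$, $y:=u_1/u_0$. The field $K$ has odd degree $\ell$ over $k(x,u_1/u_0,\ldots,u_{d-1}/u_0)$. By Example \ref{exfun}, there is an admissible class for the extension $\wK:=K(s,a,b)$ given by \eqref{curve}. Let $X$, $Y$ be the corresponding torsors. Let $\mathcal X$, $\mathcal Y$ be smooth projective $k$-varieties with function fields $K(X)$, $K(Y)$, chosen so that their maps to $\bP^d$ are morphisms. We show that $\mathcal X$ and $\mathcal Y$ have the required properties.

The general fibers of these morphisms are rational, so $\mathcal X$ and $\mathcal Y$ are rationally connected \cite[Cor.\,1.3]{GHS}. By Theorem \ref{struct}, $\mathcal X\times\bP^1\approx\mathcal Y\times\bP^1$.

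2. Let $D$ be the smooth projective curve with function field $k(s,a,b)$. It covers the curve $a^2=s(1+s^r)$, so its genus is at least $2$. The morphism $x\colon D\to\bP^1$ is branched exactly over $0$, $1$, $\infty$. The field $\wK$ is the function field of the hypersurface
\[
S:=\{P=xQ\}\subset\bP^d\times D.
\]
The total space of the pencil spanned by $P$ and $Q$ is smooth, and so are its members over $0$, $1$, $\infty$. Hence $S$ is smooth. Its canonical sheaf is the restriction of the ample sheaf
\[
\mathcal O_{\bP^d}(\ell-d-1)\boxtimes\big(\Omega^1_D\otimes x^*\mathcal O_{\bP^1}(1)\big).
\]
So $\wK$ is of general type. In view of \eqref{rank}, Theorem \ref{rel} applies to $X$ and $Y$. In particular, $\mathcal X$ and $\mathcal Y$ are not ruled.

3. Suppose that there is a $k$-isomorphism $\varphi\colon K(X)\to K(Y)$. By Theorem \ref{rel}(ii), it restricts to an automorphism $\psi$ of $K$. Then $Y$ is $K$-birational to the base change of $X$ along $\psi$. By Theorem \ref{rig}(ii), $T$ is isomorphic to its base change along $\psi$. Comparing splitting fields, we see that $\psi$ extends to an automorphism of $\wK$. So $\psi$ permutes the valuations of $K/k$ that ramify in $\wK$.

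The prime divisors of $\bP^d$ that ramify are $H_0$, $H_1$, $H_\infty$, and they are of general type. A valuation whose center on $\bP^d$ has codimension at least $2$ has a ruled residue field \cite{Ab}. Therefore $\psi$ permutes the three valuations defined by the $H_i$.

Since $H_i$ is smooth, $H^0(\bP^d,\Omega^d(H_i))$ is exactly the space of rational $d$-forms that have order $\geqslant-1$ along $H_i$ and order $\geqslant0$ at all other valuations. So $\psi$ permutes these three spaces. Each of them defines the Veronese embedding of $\bP^d$ of degree $\ell-d-1$. Hence $\psi$ is induced by a projective transformation that permutes the $H_i$. By the choice of $P$ and $Q$, we get $\psi={\rm id}$.

Thus $\varphi$ is a $K$-isomorphism, which contradicts Theorem \ref{struct}. So $\mathcal X\not\approx\mathcal Y$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{odd}}]
By \cite{Pn00}, there are smooth projective $k$-curves $C_1$, $C_2$ of genera $3$ and $4$ without nontrivial automorphisms. Let $K:=k(C_1\times C_2)$. Nonconstant maps from a curve to $C_i$ do not move in families, so every rational map $C_1\times C_2\dashrightarrow C_i$ factors through a projection. Hence $K$ has no nontrivial $k$-automorphisms.

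Choose functions $x\in k(C_1)$ and $y\in k(C_2)$ of odd degree. Then $[K:k(x,y)]$ is odd, and Example \ref{exfun} and Theorem \ref{struct} provide a pair of torsors $X$, $Y$ over $K$. Take $k$-varieties with function fields $K(X)$ and $K(Y)$. They have property (iii).

Every rational map from a geometrically rational variety to $C_i$ is constant. Therefore, if $K(X)=E(u)$ with $k\subset E$ and $u$ transcendental over $E$, then $K\subset E$; the same holds for $Y$. For the same reason, a $k$-isomorphism $K(X)\to K(Y)$ maps $K$ onto $K$, and so is a $K$-isomorphism. Properties (i) and (ii) over $k$ thus follow from the same properties over $K$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{tori}}]
Let $X$, $Y$ be as in Theorem \ref{main}, and let $W:=X\times\bP^1\approx Y\times\bP^1$. The standard actions of $\Gm$ on the two factors $\bP^1$ give one-dimensional tori $S_X,S_Y\subset\Bir W$ with fields of invariants $k(X)$ and $k(Y)$. These fields are not $k$-isomorphic, so the tori are not conjugate.

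Suppose that $S_X$ lies in a torus $S\subset\Bir W$ of dimension at least $2$. A faithful action of a torus is generically free, so $k(W)^S$ has smaller transcendence degree than $k(X)$. The torus $S$ acts rationally on $X$, with field of invariants $k(W)^S$. For a rational action of a connected solvable affine group, the function field is purely transcendental over the field of invariants (\cite[Thm.\,1]{Ma}, \cite[Thm.\,1]{Po}). Hence $X$ is ruled, a contradiction. So $S_X$ is maximal, and the same argument applies to $S_Y$.
\end{proof}

\end{document}
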